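\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\curl}{\mathrm{curl}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[The Clebsch system]{The Clebsch system: the critical H\"older
exponent for inducing closed two-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical H\"older exponent for the system $f^*\Omega=\omega$,
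which asks to induce a given closed two-form $\omega$ on a $d$-dimensional
manifold by a map into a symplectic manifold of dimension $2m<d$. The exponent
equals $\frac{m+1}{m+2}$, whatever the value of $d$.

For $\frac12<\alpha<\frac{m+1}{m+2}$, every continuous map which pulls back
$[\Omega]$ to $[\omega]$ is a uniform limit of $\cC^{0,\alpha}$ solutions.
For $\alpha>\frac{m+1}{m+2}$, the constraints known for smooth solutions
remain in force: $\omega$ has rank at most $2m$, and $\omega^m\wedge\dd f=0$.

As an application, the vorticity of any smooth velocity field on a closed
three-manifold has global Clebsch potentials of class $\cC^{0,\alpha}$ for
all $\alpha<\frac23$, whereas potentials with $\alpha>\frac23$ force the
helicity to vanish.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the representation of a closed two-form by means
of a prescribed number of pairs of potentials. Let $\omega$ be a closed two-form
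on a $d$-dimensional manifold $M$, and let $(N,\Omega)$ be a symplectic manifold
of dimension $2m$. We seek a map $f$ such that:
\begin{equation*}\tag{C}\label{C}
\begin{split}
& f:M\to N,\\
& f^*\Omega=\omega \quad\mbox{ in }\; M.
\end{split}
\end{equation*}
For $N=\R^{2m}$ with its standard form $\Omega_0$, and
$f=(p_1,q_1,\ldots,p_m,q_m)$, this reads:
$$\sum_{k=1}^m \dd p_k\wedge \dd q_k=\omega.$$
The case $d=3$, $m=1$ goes back to Clebsch \cite{Clebsch}, who wrote the
vorticity of a fluid as $\curl v=\nabla p\times\nabla q$. We accordingly call
(\ref{C}) the Clebsch system.

\bigskip

\noindent Smooth solutions are plentiful once $m$ is large in terms of $d$, see
\cite{Tischler}, \cite[Section 3.4]{GromovPDR} and \cite{Yoshida}. When $d>2m$,
they are exceptional. Indeed, $N$ carries no nonzero forms of degree above $2m$,
so every $\cC^1$ solution satisfies:
\begin{equation}\label{constraints}
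\omega^{m+1}=0,\qquad \omega^m\wedge \dd f=0.
\end{equation}
The first condition bounds the rank of $\omega$. The second one says, in the
setting of Clebsch, that $p$ and $q$ are constant along the vortex lines. Thus a
single pair of smooth potentials cannot describe chaotic vorticity fields, and
it cannot describe those of nonzero helicity either \cite{Moffatt}. It may even
fail to exist locally, near a zero of the vorticity \cite{GH}.

\bigskip

\noindent The system (\ref{C}) is meaningful far below $\cC^1$. By the theory of
Young's integral and of distributional Jacobians \cite{Young, BN, Zust1}, the
form $f^*\Omega$ is well defined for $f\in\cC^{0,\alpha}$ with $\alpha>\frac12$.
It is the distributional limit of $f_n^*\Omega$ along any smooth maps $f_n$ that
converge to $f$ in some $\cC^{0,\alpha'}$ with $\alpha'>\frac12$ (see
Lemma \ref{lem_pull}). This raises the question familiar from isometric
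immersions \cite{CDS} and from the Euler equations \cite{DS}: at which exponent
do the constraints (\ref{constraints}) disappear, and is anything left in their
place?

\medskip

\noindent The closest earlier results concern the homogeneous system
$f^*\Omega_0=0$, whose solutions are, locally, the projections of H\"older maps
into the Heisenberg group $\mathbb{H}^m$. Gromov \cite{GromovCC} showed that
$\R^{m+1}$ has no $\cC^{0,\alpha}$ embedding in $\mathbb{H}^m$ when
$\alpha>\frac{m+1}{m+2}$; proofs by means of differential forms are given in
\cite{Pansu, HMS}. For $m=1$ and $\alpha>\frac23$, Z\"ust \cite{Zust2} proved
that H\"older maps from simply connected manifolds to $\mathbb{H}^1$ factor
through trees, and Wenger and Young \cite{WY} proved that this fails for every
$\alpha<\frac23$. More recently, Schikorra \cite{Schikorra} has used corrugations
to construct H\"older solutions of Pfaffian equations.

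\medskip

\noindent To our knowledge, the threshold for a general right hand side $\omega$
has not been identified for any $d>2m$. We prove that it equals
$\frac{m+1}{m+2}$ for {\em all $d>2m$ and all targets $N$}, and that below it
the only obstruction to solving (\ref{C}) is cohomological. Our arguments do not
decide what happens at the threshold exponent itself.

\subsection{Flexibility below the critical exponent}
Our main result is:

\begin{theorem}\label{th_flex}
Let $M$ be a closed manifold, $(N,\Omega)$ a symplectic manifold of dimension
$2m$ equipped with a Riemannian distance, and $f_0:M\to N$ a smooth map.
Assume that:
$$\omega=f_0^*\Omega+\dd a,$$
for a one-form $a$ of class $\cC^{0,\beta}$, $\beta\in(0,1]$. Fix $\epsilon>0$
and an exponent:
\begin{equation}\label{range}
\frac12<\alpha<\min\Big\{\frac{1+\beta}{2},\frac{m+1}{m+2}\Big\}.
\end{equation}
Then there exists $f\in\cC^{0,\alpha}(M,N)$ with:
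$$\sup_M \mathrm{dist}(f,f_0)\leq\epsilon\qquad\mbox{ and }\qquad
f^*\Omega=\omega \quad\mbox{ in }\; M.$$
\end{theorem}

\noindent For smooth $\omega$, the assumption is the identity
$[\omega]=f_0^*[\Omega]$ in de Rham cohomology, which is also necessary.
In that case $\beta=1$, and $f_0$ may be merely continuous, by approximation.
A version with compact supports in $\R^d$ is given in Theorem \ref{th_local}.

\bigskip

\noindent To state the ``stage'' construction behind Theorem \ref{th_flex},
identify $\R^{2m}$ with $\C^m$. For $z,w\in\C^m$ we write
$[z,w]=\mathrm{Im}\sum_k\bar z_kw_k$ and
$\langle z,w\rangle=\mathrm{Re}\sum_k\bar z_kw_k$. Given smooth maps $f,w$ into
$\C^m$, or into $\C$, define the one-forms:
\begin{equation}\label{def_rho}
\sigma(w)=\frac12[w,\dd w],\qquad \rho(f,w)=[w,\dd f]+\sigma(w).
\end{equation}
The form $\rho(f,w)$ records the effect of adding $w$ to $f$, because:
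\begin{equation}\label{d_rho}
\dd\rho(f,w)=(f+w)^*\Omega_0-f^*\Omega_0.
\end{equation}

\begin{theorem}\label{th_stage}
Let $f:\R^d\to\C^m$ be a smooth map and $e$ a smooth one-form on $\R^d$, with:
\begin{equation}\label{data}
\|\nabla^{(r)}\dd f\|_0+\|\nabla^{(r)}e\|_0\leq A_r\quad\mbox{ for all }\; r\geq0.
\end{equation}
Then, for every $K\geq1$, there exist smooth $w:\R^d\to\C^m$ and
$\tau:\R^d\to\R$, both supported in $\supp e$, such that:
\begin{equation}\label{stage_bds}
\|w\|_0\leq\frac{C}{K},\qquad \|\nabla w\|_0\leq CK,\qquad
\|e-\rho(f,w)-\dd\tau\|_0\leq\frac{C}{K^m}.
\end{equation}
The constant $C$ depends only on $d$, $m$ and the sequence $\{A_r\}_{r\geq0}$.
\end{theorem}

\smallskip

\noindent Here is how the power $K^m$ arises. A stage consists of $m$ ``steps'',
one for each complex coordinate of $\C^m$. In the $j$-th step, the $j$-th
coordinate traces loops of size $K^{-j}$ with speed of order $K$. The enclosed
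area cancels the whole current deficit, of size $K^{1-j}$, and leaves an error of
size $K^{-j}$. The treatment of deficits of successive orders within one stage,
with the oscillations distributed over the available target directions, appears
for isometric immersions and the Monge-Amp\`ere system in the works of
K\"all\'en \cite{Kallen} and Lewicka \cite{Lewicka}. Since the kernel of the
deficit need not be integrable, we use linear phases on the sets where its
coefficients are almost constant, as De Lellis and Sz\'ekelyhidi did in \cite{DS}.

\medskip

\noindent The difficulty is that, from the second step on, these sets are thin in
the directions of the previous oscillations. The cut-off errors in such directions
are as large as the deficit that was to be removed. We resolve this by using
{\em immersed} loops, built from lopsided figure eights, whose velocity stays away
from zero also where several phases overlap. Displacing an immersed loop along
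its normal changes the swept area at first order. Consequently, a coordinate that
has already been used can absorb all later errors in its own direction of
oscillation. Figure eights are a classical tool for immersed curves
\cite{GromovPDR}; the family that we need is given by a product formula in
Lemma \ref{lem_loops}.

\subsection{Rigidity above the critical exponent}
The expression $(f^*\Omega)^{m+1}$ involves $2m+2$ derivatives of $f$, so a direct
passage to the limit in (\ref{constraints}) would require
$\alpha>\frac{2m+1}{2m+2}$. By a descending induction, we never have to handle
more than $m+2$ derivatives at once.

\begin{theorem}\label{th_rigid}
Let $\omega$ be a smooth closed two-form on a manifold $M$, and let
$f\in\cC^{0,\alpha}_{loc}(M,N)$ solve (\ref{C}), with $\alpha>\frac{m+1}{m+2}$. Then:
\begin{itemize}
\item[(i)] $\omega^{m+1}=0$,
\item[(ii)] $\omega^m\wedge\dd(y\circ f)=0$ in the sense of distributions, for
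every local Darboux coordinate $y$ on $N$,
\item[(iii)] if $M$ is closed and oriented, $d=2m+1$, $N=\R^{2m}$, and
$\omega=\dd a$ with $a$ smooth, then $\int_M a\wedge\omega^m=0$.
\end{itemize}
\end{theorem}

\noindent Together, the two theorems give:

\begin{corollary}\label{cor_sharp}
Let $M$ be a closed oriented manifold of dimension $d>2m$ and let
$\alpha\in(\frac12,1]$. Consider the statement: every smooth exact two-form on
$M$ equals $\sum_{k=1}^m\dd p_k\wedge\dd q_k$ for some
$p_k,q_k\in\cC^{0,\alpha}(M)$. It is true for $\alpha<\frac{m+1}{m+2}$ and false
for $\alpha>\frac{m+1}{m+2}$. In the latter range, and for any target
$(N,\Omega)$ of dimension $2m$, the conclusion of Theorem \ref{th_flex} fails for
some smooth $f_0$ and $a$.
\end{corollary}

\noindent In the same way, Theorems \ref{th_local} and \ref{th_rigid} show that
for $n>m$ the unit ball of $\R^{2n}$ admits symplectic $\cC^{0,\alpha}$ maps into
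the lower dimensional space $\R^{2m}$ when $\alpha<\frac{m+1}{m+2}$, and admits
none when $\alpha>\frac{m+1}{m+2}$.

\subsection{Clebsch potentials in three dimensions}
On an oriented Riemannian three-manifold, we identify a vector field $X$ with the
two-form $\iota_X\mathrm{vol}$, so that $\nabla p\times\nabla q$ stands for
$\dd p\wedge\dd q$. We have the following application, whose last part concerns
the spherical Clebsch variables of \cite{KM}:

\begin{theorem}\label{th_clebsch}
Let $M$ be a closed oriented Riemannian three-manifold, and let $v$ be a smooth
vector field on $M$.
\begin{itemize}
\item[(i)] For $\alpha\in(\frac12,\frac23)$, the pairs
$(p,q)\in\cC^{0,\alpha}(M,\R^2)$ with $\curl v=\nabla p\times\nabla q$ are dense
in $\cC^0(M,\R^2)$.
\item[(ii)] If such a pair exists with $\alpha>\frac23$, then $p,q$ are constant
along the integral curves of $\curl v$, and $\int_M\langle v,\curl v\rangle=0$.
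\item[(iii)] For $\alpha\in(\frac12,\frac23)$, the vorticity of any smooth solution
to the incompressible Euler equations on $M\times[0,T]$ equals
$\nabla p\times\nabla q$ at all times, for some $p,q\in\cC^{0,\alpha}(M\times[0,T])$
transported by the flow.
\item[(iv)] For $\alpha\in(\frac12,\frac23)$, every smooth closed two-form on $M$
with integer periods is the pull-back of the area form of total mass $1$ on
$\mathbb{S}^2$, by a map of class $\cC^{0,\alpha}$.
\end{itemize}
\end{theorem}

\subsection{Organization of the paper and notation}
Section \ref{sec_step} contains the loops used in a ``step'' and the auxiliary
lemmas. Theorem \ref{th_stage} is proved in section \ref{sec_stage}. In section
\ref{sec_iter} we iterate the stages and obtain Theorem \ref{th_flex}. Section
\ref{sec_rigid} is devoted to rigidity, and section \ref{sec_appl} to
Theorem \ref{th_clebsch}.

\medskip

\noindent We write $\|\cdot\|_0$ for the supremum norm, $\|\cdot\|_{0,\alpha}$ for
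the H\"older norm, and $\nabla^{(r)}$ for the array of partial derivatives of
order $r$. Norms and convolutions of differential forms on $\R^d$ are taken
coefficientwise. The imaginary unit is $\ii$. The value of the constant $C$ may
differ between occurrences.

\section{Convex integration: the ``step'' and auxiliary lemmas}\label{sec_step}

We begin with three identities for the forms in (\ref{def_rho}). The last one
describes the normal displacement of a curve with tangent $V$. Its main feature
is that $\dd c$ enters only through an exact term.

\begin{lemma}\label{lem_ident}
For smooth maps $f,g,w:\R^d\to\C^m$ there holds:
\begin{align}
&\rho(f,g+w)=\rho(f,g)+\rho(f+g,w)+\frac12\dd[g,w],\label{id1}\\
&\rho(f+w,g)=\rho(f,g)-[\dd g,w]+\dd[g,w].\label{id2}
\end{align}
For smooth $f,g,V:\R^d\to\C$ and $c:\R^d\to\R$ there holds:
\begin{equation}\label{id3}
\rho(f,g-\ii cV)=\rho(f,g)+c\,\langle V,\dd(f+g)\rangle+c^2\sigma(V)
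-\frac12\dd[g,\ii cV].
\end{equation}
\end{lemma}

\begin{proof}
Both (\ref{id1}) and (\ref{id2}) follow by expanding and using
$[g,\dd w]=\dd[g,w]+[w,\dd g]$. To get (\ref{id3}), take $w=-\ii cV$ in
(\ref{id1}). Then $[w,z]=c\langle V,z\rangle$ for all $z\in\C$, while
$\sigma(w)=\frac12[cV,V\dd c+c\,\dd V]=c^2\sigma(V)$.
\end{proof}

\smallskip

\noindent Next, we construct the loops. For $n\geq1$ define the compact set:
$$\cK=\big\{(\chi,\zeta)\in[0,1]^n\times\C^n;~ |\zeta_\nu|=\chi_\nu
\mbox{ for all } \nu=1\ldots n,\;\mbox{ and }\max_\nu\chi_\nu=1\big\}.$$
Later on, $\chi_\nu$ will be cut-off functions and the arguments of $\zeta_\nu$
will be fast phases. For a smooth function $\Phi$ on $\R^n\times\C^n$, we denote:
$$\partial\Phi(\chi,\zeta)=\frac{\dd}{\dd t}\Big|_{t=0}
\Phi\big(\chi,e^{9\ii t}\zeta_1,e^{9^2\ii t}\zeta_2,\ldots,e^{9^n\ii t}\zeta_n\big).$$

\begin{lemma}\label{lem_loops}
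Fix a point $o\in\cK$. There exist smooth functions $\Gamma:\R^n\times\C^n\to\C$
and $T:\R^n\times\C^n\to\R$, vanishing at $o$, such that:
\begin{equation}\label{loops}
\partial\Gamma\neq0\qquad\mbox{ and }\qquad
\frac12[\Gamma,\partial\Gamma]=1+\partial T\qquad\mbox{ on }\;\cK.
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1. (The velocity)} For $(s,z)\in\R\times\C$, let:
$$u_0=1-s^2,\quad u_1=\frac{3\ii}{4}sz,\quad u_{-1}=\frac{\ii}{4}s\bar z,\quad
u_2=-\frac12z^2,\quad u_{-2}=-\frac12\bar z^2.$$
When $s\in[0,1]$ and $z=se^{\ii\theta}$, we have:
$$\sum_{r=-2}^2u_r(s,z)=1-s^2+s^2\Big(-\cos2\theta-\frac12\sin\theta+\ii\cos\theta\Big).$$
This number is nonzero: if its imaginary part vanishes then $s=0$ or
$\cos\theta=0$, and in both cases the real part is at least $\frac12$.
Hence the following polynomial has no zeros on $\cK$:
$$U=\prod_{\nu=1}^n\sum_{r=-2}^2u_r(\chi_\nu,\zeta_\nu)
=\sum_{\kappa\in\{-2,\ldots,2\}^n}U_\kappa,\qquad\mbox{ where }\;
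U_\kappa=\prod_{\nu=1}^nu_{\kappa_\nu}(\chi_\nu,\zeta_\nu).$$
We have $\partial U_\kappa=\ii\lambda_\kappa U_\kappa$ with
$\lambda_\kappa=\sum_\nu9^\nu\kappa_\nu$, and the numbers $\lambda_\kappa$ are
pairwise distinct. Further, $U_0=\prod_\nu(1-\chi_\nu^2)$ vanishes on $\cK$.
Consequently:
$$\Gamma_0=\sum_{\kappa\neq0}\frac{U_\kappa}{\ii\lambda_\kappa}
\qquad\mbox{ satisfies }\quad \partial\Gamma_0=U\neq0\;\mbox{ on }\;\cK.$$

\smallskip

{\bf 2. (The area)} For $\kappa\neq\kappa'$, the product $\bar U_\kappa U_{\kappa'}$
equals $\partial(\bar U_\kappa U_{\kappa'})/(\ii(\lambda_{\kappa'}-\lambda_\kappa))$.
Thus, for some real valued polynomial $T_0$:
$$[\Gamma_0,\partial\Gamma_0]=S+\partial T_0,\qquad\mbox{ where }\;
S=\sum_{\kappa\neq0}\frac{|U_\kappa|^2}{\lambda_\kappa}\;\mbox{ and }\;\partial S=0.$$
We claim that $S>0$ on $\cK$. Split the sum into groups of four terms, by fixing
the last index $\nu$ with $\kappa_\nu\neq0$ and the entries
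$\kappa_1,\ldots,\kappa_{\nu-1}$. On $\cK$, such a group contributes:
$$\frac{\chi_\nu^4}{9^\nu}\prod_{\mu\neq\nu}|u_{\kappa_\mu}(\chi_\mu,\zeta_\mu)|^2\cdot
\Big(\frac{9}{16(1+t)}-\frac{1}{16(1-t)}+\frac{1}{4(2+t)}-\frac{1}{4(2-t)}\Big),$$
where $t=\sum_{\mu<\nu}9^{\mu-\nu}\kappa_\mu\in[-\frac14,\frac14]$. The last
factor is at least $\frac9{20}-\frac1{12}+\frac19-\frac17>0$. So every group
contributes a nonnegative amount, which is positive unless all four of its
$U_\kappa$ vanish. Since $U\neq0$ and $U_0=0$, the claim follows.

\smallskip

{\bf 3. (Normalization)} Let $F\in\cC^\infty(\R)$ satisfy $F(s)=(2/s)^{1/2}$ on the
compact set $S(\cK)$. Then $\Gamma_1=F(S)\Gamma_0$ and $T_1=\frac12F(S)^2T_0$
obey (\ref{loops}). It remains to take $\Gamma=\Gamma_1-\Gamma_1(o)$ and
$T=T_1-T_1(o)-\frac12[\Gamma_1(o),\Gamma_1]$.
\end{proof}

\smallskip

\noindent We now fix a nonnegative $\phi\in\cC_c^\infty(B(0,1))$ with
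$\int_{\R^d}\phi=1$, and set $\phi_l(x)=l^{-d}\phi(x/l)$. The following estimates
are standard, compare \cite{CDS}:

\begin{lemma}\label{lem_moll}
For all $l>0$, $r\geq0$ and $\alpha\in(0,1]$, with $C$ depending only on $\phi$ and $r$:
\begin{align}
&\|\nabla^{(r)}(g*\phi_l)\|_0\leq Cl^{-r}\|g\|_0,\qquad
\|g-g*\phi_l\|_0\leq l^\alpha\|g\|_{0,\alpha},\label{moll1}\\
&\|\nabla(g*\phi_l)\|_0+\Big\|\frac{\dd}{\dd l}(g*\phi_l)\Big\|_0
\leq Cl^{\alpha-1}\|g\|_{0,\alpha},\label{moll2}\\
&\big\|\nabla^{(r)}\big((gh)*\phi_l-(g*\phi_l)(h*\phi_l)\big)\big\|_0
\leq Cl^{1-r}\|\nabla g\|_0\|h\|_0.\label{moll3}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows by differentiating the kernel. The left hand sides of the
other ones do not change when a constant is added to $g$. To estimate them at a
point $x$ we may thus assume that $g(x)=0$, so that on $B(x,l)$ the function $|g|$
is bounded by $l^\alpha\|g\|_{0,\alpha}$, respectively by $l\|\nabla g\|_0$.
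We again let all derivatives fall on the kernels.
\end{proof}

\smallskip

\noindent The last lemma is a known construction of distributional Jacobians
\cite{BN, Zust1}. We include the proof, since the rate in (\ref{rate}) will be
needed in section \ref{sec_rigid}.

\begin{lemma}\label{lem_pull}
Let $P$ be a constant $j$-form on $\R^{2m}$, $j\geq1$, and let
$f\in\cC^{0,\alpha}(\R^d,\R^{2m})$ with $\alpha>1-\frac1j$. Denote $f_l=f*\phi_l$.
Then $f_l^*P$ has a distributional limit $f^*P$ as $l\to0$, and:
\begin{equation}\label{rate}
f_l^*P-f^*P=\dd B_l\qquad\mbox{ with }\quad
\|B_l\|_0\leq C\|f\|_{0,\alpha}^j\,l^{1-j(1-\alpha)}.
\end{equation}
The map $f\mapsto f^*P$ is continuous from $\cC^{0,\alpha}$ to distributions.
\end{lemma}

\begin{proof}
We may assume that $P=\dd y_1\wedge\ldots\wedge\dd y_j$, and write $f^i=y_i\circ f$.
Then $\frac{\dd}{\dd l}f_l^*P=\dd E_l$, where:
$$E_l=\sum_{i=1}^j(-1)^{i-1}\frac{\dd f_l^i}{\dd l}\,
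\dd f_l^1\wedge\ldots\wedge\widehat{\dd f_l^i}\wedge\ldots\wedge\dd f_l^j.$$
By (\ref{moll2}) we have $\|E_l\|_0\leq C\|f\|_{0,\alpha}^jl^{-j(1-\alpha)}$, which
is integrable near $l=0$. This gives (\ref{rate}) with $B_l=\int_0^lE_t\,\dd t$.
Continuity follows from $f^*P=f_1^*P-\dd B_1$, because $f_1^*P$ and $B_1$ are
bounded multilinear expressions in $f^1,\ldots,f^j\in\cC^{0,\alpha}$.
\end{proof}

\noindent Applied to $P=\Omega_0$ in charts of $M$ and Darboux charts of $N$, the
lemma justifies the definition of $f^*\Omega$ given in the introduction. That
definition is clearly invariant under diffeomorphisms of $M$.

\section{The ``stage'' construction: a proof of Theorem \ref{th_stage}}\label{sec_stage}

\begin{proof}[Proof of Theorem \ref{th_stage}]
{\bf 1. (Classes of coefficients)} We fix $d$, $m$ and $\{A_r\}_{r\geq0}$. In this
proof, a function or a form on $\R^d$ means a {\em family} of smooth ones, indexed
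by all the triples $(K,f,e)$ with $K\geq1$ and (\ref{data}). It is called
{\em bounded} when it is bounded uniformly over the family. All constants will then
automatically have the required dependence. We write $f=(f_1,\ldots,f_m)$ and
$O=\R^d\setminus\supp e$.

Let $\cR_0$ consist of the real functions whose derivatives of each order $r\geq0$
are bounded. It contains the constant $1/K$ and the coefficients of $e$ and of the
real and imaginary parts of $\dd f_k$. We will define classes
$\cR_0\subset\cR_1\subset\ldots\subset\cR_m$ of bounded functions, each with the
property:
\begin{equation}\label{closed}
\Phi(u_1,\ldots,u_s)\in\cR_j\quad\mbox{ for all }\; u_1,\ldots,u_s\in\cR_j
\;\mbox{ and every fixed }\;\Phi\in\cC^\infty(\R^s).
\end{equation}
In particular, each $\cR_j$ is an algebra. We will also define real one-forms
$b_1,\ldots,b_m$, and set:
$$\cH_j=\sum_{r=1}^d\cR_j\,\dd x_r,\qquad \cL_j=\cH_j+\sum_{k=1}^j\cR_j\,b_k.$$
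A complex valued function or form is said to belong to one of these classes when
its real and imaginary parts do. Note that $\cR_j\subset K\cR_j$, since $1/K\in\cR_0$.

\medskip

{\bf 2. (The inductive statement)} For each $j=0\ldots m$ we construct the class
$\cR_j$, a function $\tau_j$, a real form $h_j\in\cH_j$, and for $k=1\ldots j$ the
complex functions $g_k,V_k$ and real functions $c_{k,j}$, with:
\begin{equation}\label{I1}
g_k\in K^{-k}\cR_k,\qquad V_k\in\cR_k,\qquad
c_{k,j}\in\sum_{i=k+1}^jK^{-i}\cR_i,
\end{equation}
so in particular $c_{j,j}=0$. The forms $b_k$ are given by:
$$b_k=\langle V_k,\dd(f_k+g_k)\rangle.$$
We require that $\tau_j,h_j,g_k,c_{k,j}$ vanish on $O$, and that:
\begin{align}
&\dd u\in K^j\cL_j\quad\mbox{ for all }\; u\in\cR_j,\label{I2}\\
&\cL_j\subset K\cH_j,\label{I3}\\
&e=\sum_{k=1}^j\Big(\rho(f_k,g_k)+c_{k,j}b_k+c_{k,j}^2\,\sigma(V_k)\Big)
+\dd\tau_j+K^{-j}h_j.\label{I4}
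\end{align}
At $j=0$ all of this holds with $\tau_0=0$ and $h_0=e$. In steps 3--6 we assume
that the construction has been carried out up to some $j<m$, and we pass to $j+1$.

\medskip

{\bf 3. (Induction definition: phases)} Write $h_j=\sum_rH_r\dd x_r$, where
$H=(H_1,\ldots,H_d)$ has entries in $\cR_j$. Let $Z_1,\ldots,Z_n$ be the $n=2^d$
cosets of $2\Z^d$ in $\Z^d$. For a fixed $\Psi\in\cC_c^\infty((-1,1)^d,\R)$, for
$\nu=1\ldots n$ and $\kappa\in\{0,1\}$, define:
$$W_{\nu,\kappa}[\Psi](x)=\sum_{\xi\in Z_\nu}\Psi\big(KH(x)-\xi\big)
\exp\big(\ii\kappa9^\nu K^{j+1}\langle\xi,x\rangle\big).$$
At each point at most one term is nonzero, so these functions are bounded. Let
$\cR_{j+1}$ consist of all $\Phi(u_1,\ldots,u_s)$, where $\Phi$ is a fixed smooth
function, and each $u_i$ is either in $\cR_j$ or is the real or imaginary part of
some $W_{\nu,\kappa}[\Psi]$. Then (\ref{closed}) holds for $\cR_{j+1}$.

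Denote by $y$ the variable of $\Psi$. Substituting $\xi=KH-y$ in the derivative of
the phase, we obtain:
\begin{equation}\label{dW}
\begin{split}
\dd W_{\nu,\kappa}[\Psi]=\;&\ii\kappa9^\nu K^{j+2}\,W_{\nu,\kappa}[\Psi]\,h_j\\
&+K^{j+1}\sum_{r=1}^d\Big(W_{\nu,\kappa}\Big[\frac{\partial\Psi}{\partial y_r}\Big]
K^{-j}\dd H_r-\ii\kappa9^\nu\,W_{\nu,\kappa}[y_r\Psi]\,\dd x_r\Big).
\end{split}
\end{equation}
By (\ref{I2}), the forms $K^{-j}\dd H_r$ belong to $\cL_j$.

Fix now $\psi\in\cC_c^\infty((-1,1)^d,[0,1])$ equal to $1$ on
$[-\frac12,\frac12]^d$, and set:
$$\chi_\nu=W_{\nu,0}[\psi],\qquad\zeta_\nu=W_{\nu,1}[\psi]\qquad
\mbox{ for }\;\nu=1\ldots n.$$
The map $(\chi,\zeta)$ takes values in $\cK$. On $O$ we have $H=0$, so only the
lattice point $\xi=0$ contributes there. Hence, on $O$, the map $(\chi,\zeta)$
equals a fixed point $o\in\cK$, and the functions
$W_{\nu,\kappa}[\partial\psi/\partial y_r]$ and $W_{\nu,\kappa}[y_r\psi]$ vanish.

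Let $\cM$ be the set of linear combinations of $\dd x_1,\ldots,\dd x_d,b_1,\ldots,b_j$
whose coefficients belong to $\cR_{j+1}$ and vanish on $O$. By (\ref{dW}) and the
chain rule, for every fixed smooth $\Phi$:
\begin{equation}\label{chain}
\dd\big(\Phi(\chi,\zeta)\big)\in K^{j+2}\,(\partial\Phi)(\chi,\zeta)\,h_j+K^{j+1}\cM.
\end{equation}

\medskip

{\bf 4. (Induction definition: loops)} With $\Gamma$ and $T$ as in
Lemma \ref{lem_loops}, define:
$$g_{j+1}=K^{-j-1}\Gamma(\chi,\zeta),\qquad V_{j+1}=(\partial\Gamma)(\chi,\zeta),\qquad
\tau_{j+1}=\tau_j-K^{-2j-2}\,T(\chi,\zeta).$$
The functions $g_{j+1},V_{j+1}$ comply with (\ref{I1}), and $g_{j+1},\tau_{j+1}$
vanish on $O$. By (\ref{chain}):
\begin{equation}\label{dg}
\dd g_{j+1}\in KV_{j+1}h_j+\cM,\qquad\mbox{ hence }\quad
b_{j+1}\in K|V_{j+1}|^2h_j+\cM+\cH_{j+1}.
\end{equation}
Since $\cM\subset K\cH_{j+1}$ by (\ref{I3}), we get $b_{j+1}\in K\cH_{j+1}$. This
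proves (\ref{I3}) at $j+1$.

The function $\partial\Gamma$ has no zeros on the compact set $\cK$, so
$|V_{j+1}|^{-2}\in\cR_{j+1}$ by (\ref{closed}). We may therefore solve the second
relation in (\ref{dg}) for $Kh_j$, which gives:
\begin{equation}\label{key}
Kh_j\in\cL_{j+1}.
\end{equation}
This is the only place where the loops need to be immersed. From (\ref{dW}) and
(\ref{key}) it follows that $\dd W_{\nu,\kappa}[\Psi]\in K^{j+1}\cL_{j+1}$ for
every $\Psi$. The differentials of elements of $\cR_j$ lie in the same set. By the
chain rule, (\ref{I2}) holds at $j+1$.

\medskip

{\bf 5. (Cancelling the deficit)} By (\ref{dg}), (\ref{loops}) and (\ref{chain}),
we have:
\begin{equation*}
\begin{split}
&\sigma(g_{j+1})\in K^{-j}\big(1+(\partial T)(\chi,\zeta)\big)h_j+K^{-j-1}\cM,\\
&\dd(\tau_{j+1}-\tau_j)\in-K^{-j}(\partial T)(\chi,\zeta)\,h_j+K^{-j-1}\cM.
\end{split}\end{equation*}
Further, $[g_{j+1},\dd f_{j+1}]\in K^{-j-1}\cM$, because $\dd f_{j+1}\in\cH_0$ and
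$g_{j+1}$ vanishes on $O$. Adding the three relations, we find a form
$h'\in\cH_{j+1}$ and functions $t_1,\ldots,t_j\in\cR_{j+1}$, all real and vanishing
on $O$, such that:
\begin{equation}\label{cancel}
K^{-j}h_j=\rho(f_{j+1},g_{j+1})+\dd(\tau_{j+1}-\tau_j)
+K^{-j-1}\Big(h'+\sum_{k=1}^jt_kb_k\Big).
\end{equation}

\medskip

{\bf 6. (Absorbing the large errors)} The terms $t_kb_k$ in (\ref{cancel}) may be
of order $K$. We pass them to the earlier coordinates, by setting $c_{j+1,j+1}=0$ and:
$$c_{k,j+1}=c_{k,j}+K^{-j-1}t_k\qquad\mbox{ for }\; k=1\ldots j.$$
These functions satisfy (\ref{I1}) and vanish on $O$. Inserting (\ref{cancel}) in
(\ref{I4}) yields (\ref{I4}) at $j+1$, with:
$$h_{j+1}=h'-\sum_{k=1}^jt_k\,(c_{k,j}+c_{k,j+1})\,\sigma(V_k).$$
By (\ref{I1}) we have $c_{k,j}+c_{k,j+1}\in K^{-k-1}\cR_{j+1}$. On the other hand,
(\ref{I2}) and (\ref{I3}) at the index $k$ give
$\sigma(V_k)\in K^k\cL_k\subset K^{k+1}\cH_k$. The powers of $K$ cancel, and so
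$h_{j+1}\in\cH_{j+1}$. Since $h_{j+1}$ vanishes on $O$, the induction is complete.

\medskip

{\bf 7. (Conclusion)} Define $w=(w_1,\ldots,w_m)$ and $\tau$ by:
$$w_k=g_k-\ii c_{k,m}V_k,\qquad \tau=\tau_m+\frac12\sum_{k=1}^m[g_k,\ii c_{k,m}V_k].$$
Both vanish on $O$. By (\ref{I1}), we have $w_k\in\sum_{i=k}^mK^{-i}\cR_i$, so $Kw$
is bounded. By (\ref{I2}) and (\ref{I3}), we have $\dd w_k\in\cL_m\subset K\cH_m$,
so $K^{-1}\nabla w$ is bounded. Finally, (\ref{id3}) turns (\ref{I4}) at $j=m$ into:
$$e-\rho(f,w)-\dd\tau=K^{-m}h_m,$$
and $h_m$ is bounded. This proves (\ref{stage_bds}).
\end{proof}

\section{Induction on stages: a proof of Theorem \ref{th_flex}}\label{sec_iter}

We alternate the stages with mollification, following \cite{CDS}. The iteration is
performed on top of a given H\"older continuous map and within a given support.
This will allow us to treat the charts of a manifold one at a time.

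\begin{theorem}\label{th_local}
Let $\alpha$ satisfy (\ref{range}), and let $\alpha'\in(\alpha,1]$. Let
$u\in\cC^{0,\alpha'}(\R^d,\C^m)$, and let $a$ be a compactly supported one-form of
class $\cC^{0,\beta}$ on $\R^d$. Then, for every $\epsilon>0$, there exists
$v\in\cC^{0,\alpha}(\R^d,\C^m)$, supported in the $\epsilon$-neighbourhood of
$\supp a$, such that:
$$\|v\|_0\leq\epsilon\qquad\mbox{ and }\qquad (u+v)^*\Omega_0=u^*\Omega_0+\dd a.$$
\end{theorem}

\begin{proof}
{\bf 1. (Parameters)} By (\ref{range}), there exists $s\in(0,m)$ such that:
$$\alpha<\gamma\doteq\frac{s+1}{s+2}<\min\Big\{\alpha',\frac{1+\beta}{2}\Big\}.$$
Let $\delta_0=1+\|a\|_0$. For a large $R\geq2$ and a small $l_0>0$, to be fixed in
this order, we set $L_0=(\delta_0/l_0)^{1/2}$ and:
$$L_i=R^iL_0,\qquad \delta_i=R^{-si}\delta_0,\qquad
l_i=\frac{\delta_i}{L_i^2}=R^{-(s+2)i}l_0.$$
Then $L_il_i=(\delta_0l_0)^{1/2}(l_i/l_0)^\gamma$ and
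$\delta_i=\delta_0(l_i/l_0)^{2\gamma-1}$. Since $\gamma<\alpha'$ and
$2\gamma-1<\beta$, it follows that:
\begin{equation}\label{small}
l_i^{\alpha'}\leq l_0^{\alpha'-1/2}L_il_i\qquad\mbox{ and }\qquad
l_i^\beta\leq l_0^\beta\,\delta_i\qquad\mbox{ for all }\; i\geq0.
\end{equation}
Put $u_i=u*\phi_{l_i}$. By (\ref{moll2}) and (\ref{small}), for $l_0$ small there
holds $\|\nabla u_i\|_0\leq L_i$ for all $i$.

We will construct smooth $v_i:\R^d\to\C^m$ and $\varphi_i:\R^d\to\R$, supported
within distance $l_0+\ldots+l_{i-1}$ from $\supp a$, such that:
\begin{equation}\label{ind}
\|\nabla v_i\|_0\leq L_i,\qquad \|\cD_i\|_0\leq\delta_i,\qquad\mbox{ where }\;
\cD_i=a-\rho(u_i,v_i)-\dd\varphi_i.
\end{equation}
We start with $v_0=0$, $\varphi_0=0$. The constants $C$, $C_0$ in steps 2 and 3
depend only on $d$ and $m$.

\medskip

{\bf 2. (Mollification and one stage)} Assume (\ref{ind}) for some $i$, and
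abbreviate $l=l_i$, $L=L_i$, $\delta=\delta_i$. Let $\bar u,\bar v,\bar\varphi,\bar a$
be the convolutions of $u_i,v_i,\varphi_i,a$ with $\phi_l$, and define:
$$\bar\cD=\bar a-\rho(\bar u,\bar v)-\dd\bar\varphi
=\cD_i*\phi_l+\big(\rho(u_i,v_i)*\phi_l-\rho(\bar u,\bar v)\big).$$
The coefficients of $\rho(u_i,v_i)$ are sums of products of a component of $v_i$
with a component of $\nabla u_i$ or $\nabla v_i$. As $lL^2=\delta$, the bounds
(\ref{moll1}) and (\ref{moll3}) give for all $r\geq0$:
$$\|\nabla^{(r)}\bar\cD\|_0\leq C_r\,\delta\,l^{-r},\qquad
\|\nabla^{(r)}\dd(\bar u+\bar v)\|_0\leq C_r\,L\,l^{-r},$$
with $C_r$ depending only on $d,m,r$. Hence (\ref{data}) holds for the map
$f(y)=(\bar u+\bar v)(ly)/(Ll)$ and for the form $e$ with coefficients
$\bar\cD(ly)/\delta$. Note that $e$ is the pull-back of $\bar\cD/(Ll)^2$ under
$y\mapsto ly$, and that $\rho$ is homogeneous of degree two. We apply
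Theorem \ref{th_stage} and scale back, obtaining $w,\tau$ supported in
$\supp\bar\cD$, with:
$$\|w\|_0\leq CLl,\qquad \|\nabla(\bar v+w)\|_0\leq C_0KL,\qquad
\|\bar\cD-\rho(\bar u+\bar v,w)-\dd\tau\|_0\leq C\frac{\delta}{K^m}.$$
Here we choose $K=R/C_0$, which is admissible when $R\geq C_0$.

\medskip

{\bf 3. (The new deficit)} Define:
$$v_{i+1}=\bar v+w,\qquad
\varphi_{i+1}=\bar\varphi+\tau-\frac12[\bar v,w]-[v_{i+1},u_{i+1}-\bar u].$$
These functions have the required supports, and:
\begin{equation}\label{incr}
\|\nabla v_{i+1}\|_0\leq L_{i+1},\qquad \|v_{i+1}-v_i\|_0\leq CL_il_i.
\end{equation}
From (\ref{id1}) and (\ref{id2}) we compute:
$$\cD_{i+1}=(a-\bar a)+\big(\bar\cD-\rho(\bar u+\bar v,w)-\dd\tau\big)
+[\dd v_{i+1},u_{i+1}-\bar u].$$
By (\ref{moll1}), we have $\|u_{i+1}-\bar u\|_0\leq3l^{\alpha'}\|u\|_{0,\alpha'}$.
In view of (\ref{small}), it follows that:
$$\|\cD_{i+1}\|_0\leq C\delta_i\Big(l_0^\beta\|a\|_{0,\beta}+R^{-m}
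+R\,l_0^{\alpha'-1/2}\|u\|_{0,\alpha'}\Big).$$
Since $s<m$, we may fix $R$ so that $CR^{-m}\leq\frac12R^{-s}$. For $l_0$ small
enough, independently of $i$, the two other terms contribute at most
$\frac12R^{-s}\delta_i$. This proves (\ref{ind}) at $i+1$.

\medskip

{\bf 4. (Convergence)} Interpolating between the bounds in (\ref{incr}) and
(\ref{ind}), we get:
$$\|v_{i+1}-v_i\|_{0,\alpha}\leq CR\,L_il_i^{1-\alpha}
=CR\,\delta_0^{1/2}l_0^{1/2-\alpha}\,(l_i/l_0)^{\gamma-\alpha},$$
which is summable. Thus $v_i$ converges in $\cC^{0,\alpha}$ to some $v$. We have
$\|v\|_0\leq C\sum_iL_il_i\leq C(\delta_0l_0)^{1/2}$, and $v$ is supported within
distance $2l_0$ from $\supp a$. Both quantities are less than $\epsilon$ when $l_0$
is small. Finally, (\ref{d_rho}) gives:
$$(u_i+v_i)^*\Omega_0-u_i^*\Omega_0=\dd a-\dd\cD_i.$$
Here $\cD_i\to0$ uniformly, and $u_i\to u$ in $\cC^{0,\alpha}$ because
$\alpha<\alpha'$. By Lemma \ref{lem_pull}, we may pass to the limit.
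\end{proof}

\smallskip

\begin{proof}[Proof of Theorem \ref{th_flex}]
Cover $M$ by coordinate patches $U_1,\ldots,U_J$, such that each $f_0(\bar U_j)$
lies in the domain of a Darboux chart of $N$. After decreasing $\epsilon$, the same
holds for all maps within distance $\epsilon$ from $f_0$. Using a partition of
unity, write $a=\sum_ja_j$ with $a_j$ compactly supported in $U_j$. Choose exponents
$\alpha_0>\alpha_1>\ldots>\alpha_J=\alpha$ in the range (\ref{range}). We construct
maps $f_j\in\cC^{0,\alpha_j}(M,N)$ with:
$$\sup_M\mathrm{dist}(f_j,f_0)\leq\frac{j\epsilon}{J},\qquad
f_j^*\Omega=f_0^*\Omega+\dd(a_1+\ldots+a_j).$$
Given $f_{j-1}$, express it in the charts associated with $U_j$, and multiply it by
a smooth cut-off function equal to $1$ near $\supp a_j$. This gives a map
$u\in\cC^{0,\alpha_{j-1}}(\R^d,\C^m)$. Apply Theorem \ref{th_local} to $u$ and $a_j$,
with the exponents $\alpha_j<\alpha_{j-1}$. We may require that the resulting $v$ be
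supported in the interior of the set where the cut-off equals $1$, and that
$\|v\|_0$ be as small as we wish. Define $f_j$ as $f_{j-1}+v$ in these charts, and
as $f_{j-1}$ outside of $\supp v$. Then $f_j$ has the stated properties, and
$f=f_J$ is the desired map.
\end{proof}

\section{Rigidity: proofs of Theorem \ref{th_rigid} and Corollary \ref{cor_sharp}}\label{sec_rigid}

The first lemma says that an identity for a pulled back form may be multiplied by
further differentials of $f$, as long as their total number is at most $m+2$.
Its proof is the mollification argument used in \cite{CDS, Pansu, HMS}.

\begin{lemma}\label{lem_ideal}
Let $f\in\cC^{0,\alpha}(\R^d,\R^{2m})$ with $\alpha>\frac{m+1}{m+2}$. Let $P,Q$ be
constant forms on $\R^{2m}$, of degrees $j\geq1$ and $k\geq0$, where $j+k\leq m+2$.
Let $\eta,\eta'$ be smooth closed forms on an open set $U\subset\R^d$. Then, in $U$:
$$\eta\wedge f^*P=\eta'\qquad\mbox{ implies }\qquad
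\eta\wedge f^*(P\wedge Q)=\eta'\wedge f^*Q.$$
\end{lemma}

\begin{proof}
Since $(m+2)(1-\alpha)<1$, all the pull-backs exist by Lemma \ref{lem_pull}. With
$B_l$ as in (\ref{rate}), and since $\eta$ and $f_l^*Q$ are smooth and closed, we have:
$$\eta\wedge f_l^*(P\wedge Q)-\eta'\wedge f_l^*Q=\eta\wedge\dd B_l\wedge f_l^*Q
=\pm\,\dd\big(\eta\wedge B_l\wedge f_l^*Q\big).$$
By (\ref{rate}) and (\ref{moll2}), the form in parentheses is locally bounded by
$Cl^{1-(j+k)(1-\alpha)}$. This tends to $0$ as $l\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_rigid}]
{\bf 1.} Assertions (i) and (ii) are local. Passing to charts and cutting off, we
may assume that $f\in\cC^{0,\alpha}(\R^d,\R^{2m})$ and that $f^*\Omega_0=\omega$ in
an open set $U$. For $j=0\ldots m$, let $\mathcal{Q}_j$ be the set of forms
$\dd y_{k_1}\wedge\ldots\wedge\dd y_{k_j}$, where the indices $k_1,\ldots,k_j$ are
distinct, and each $y_k$ is one of the two coordinates $p_k,q_k$. In particular,
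$\mathcal{Q}_0=\{1\}$. We claim that:
\begin{equation}\label{descent}
\omega^{m+1-j}\wedge f^*Q=0\quad\mbox{ in }\; U,\quad\mbox{ for all }\; Q\in\mathcal{Q}_j.
\end{equation}
The cases $j=0$ and $j=1$ are, respectively, (i) and (ii).

Lemma \ref{lem_ideal}, used with $P=\Omega_0$, $\eta=1$ and $\eta'=\omega$, gives:
\begin{equation}\label{mult}
\omega\wedge f^*Q=f^*(\Omega_0\wedge Q)\quad\mbox{ for all }\;
Q\in\mathcal{Q}_j,\;\; j=0\ldots m.
\end{equation}
For $j=m$ we have $\Omega_0\wedge Q=0$, so (\ref{descent}) holds. Let now $j<m$,
and assume (\ref{descent}) at $j+1$. For $Q\in\mathcal{Q}_j$, we write:
$$\Omega_0\wedge Q=\sum_k\,(Q\wedge\dd p_k)\wedge\dd q_k,$$
where $k$ runs over the indices absent from $Q$. Each $Q\wedge\dd p_k$ belongs to
$\mathcal{Q}_{j+1}$, and hence $\omega^{m-j}\wedge f^*(Q\wedge\dd p_k)=0$. By
Lemma \ref{lem_ideal} with $\eta=\omega^{m-j}$ and $\eta'=0$, we may append the
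factor $\dd q_k$. Summing over $k$, we get
$\omega^{m-j}\wedge f^*(\Omega_0\wedge Q)=0$. By (\ref{mult}), this is
(\ref{descent}) at $j$.

\smallskip

{\bf 2.} To prove (iii), write $f=(p_k,q_k)_{k=1}^m$. Mollifying in charts, we find
smooth maps $f_l=(p_{k,l},q_{k,l})_{k=1}^m$ on $M$, with
$\|f_l-f\|_0\leq Cl^\alpha$ and $\|\dd f_l\|_0\leq Cl^{\alpha-1}$, which converge
to $f$ in $\cC^{0,\alpha'}$ for all $\alpha'<\alpha$. Since
$\omega^m=\dd(a\wedge\omega^{m-1})$, the Stokes theorem yields:
$$\int_M\Big(a-\sum_{k=1}^mp_{k,l}\,\dd q_{k,l}\Big)\wedge\omega^m
=\int_M(\omega-f_l^*\Omega_0)\wedge a\wedge\omega^{m-1}\to0\quad\mbox{ as }\; l\to0.$$
On the other hand, (ii) implies that $\int_Mq_k\,\dd p_{k,l}\wedge\omega^m=0$.
Therefore:
$$\int_Mp_{k,l}\,\dd q_{k,l}\wedge\omega^m
=\int_M(q_k-q_{k,l})\,\dd p_{k,l}\wedge\omega^m=O(l^{2\alpha-1}).$$
Letting $l\to0$, we obtain (iii).
\end{proof}

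\begin{proof}[Proof of Corollary \ref{cor_sharp}]
For $\alpha<\frac{m+1}{m+2}$, apply Theorem \ref{th_flex} with $N=\R^{2m}$ and
$f_0=0$. Let now $\alpha>\frac{m+1}{m+2}$.

If $d\geq2m+2$, take $a$ equal to $\sum_{k=1}^{m+1}x_{2k-1}\dd x_{2k}$ in a
coordinate ball. By Theorem \ref{th_rigid} (i), the form $\dd a$ is not induced by
a $\cC^{0,\alpha}$ map into any $N$ of dimension $2m$. This proves both negative
assertions, with $f_0$ constant.

If $d=2m+1$, the functional $a\mapsto\int_Ma\wedge(\dd a)^m$ has the derivative
$(m+1)\int_Ma'\wedge(\dd a)^m$ in the direction $a'$. It is therefore not
identically zero, and Theorem \ref{th_rigid} (iii) disproves the statement on exact
forms. For a general $N$, choose $f_0$ so that $p_1\circ f_0=x_d$ in a small
coordinate ball $B$, where $p_1$ is a Darboux coordinate. By the Poincar\'e lemma,
there is a smooth $a$ such that
$f_0^*\Omega+\dd a=\sum_{k=1}^m\dd x_{2k-1}\wedge\dd x_{2k}$ in $B$. By
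Theorem \ref{th_rigid} (ii), every $\cC^{0,\alpha}$ solution is independent of
$x_d$ in $B$. Such maps cannot converge uniformly to $f_0$.
\end{proof}

\section{Clebsch potentials: a proof of Theorem \ref{th_clebsch}}\label{sec_appl}

\begin{proof}[Proof of Theorem \ref{th_clebsch}]
Let $a$ be the one-form dual to $v$, so that $\omega=\dd a$ corresponds to
$X=\curl v$.

\smallskip

{\bf 1.} Every continuous map $M\to\R^2$ is a uniform limit of smooth maps $f_0$,
and $\omega=f_0^*\Omega_0+\dd(a-\sigma(f_0))$. Thus (i) follows from
Theorem \ref{th_flex} with $m=1$.

\smallskip

{\bf 2.} We have $\omega\wedge\dd p=(Xp)\,\mathrm{vol}$ and
$a\wedge\omega=\langle v,\curl v\rangle\,\mathrm{vol}$. By Theorem \ref{th_rigid},
the helicity vanishes and $Xp=Xq=0$ in the sense of distributions. In a flow box of
$X$, this means that the continuous functions $p,q$ are constant along the integral
curves. This proves (ii).

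\smallskip

{\bf 3.} Let $\Phi_t$ be the flow of a smooth solution to the Euler equations, and
let $\omega_t$ be its vorticity form. The Helmholtz law states that
$\Phi_t^*\omega_t=\omega_0$. By (i), there is $f\in\cC^{0,\alpha}(M,\R^2)$ with
$f^*\Omega_0=\omega_0$. Then $(p,q)(\cdot,t)=f\circ\Phi_t^{-1}$ satisfies (iii), by
the invariance of the pull-back under diffeomorphisms.

\smallskip

{\bf 4.} Every class in $H^2(M,\Z)$ is induced from the generator of
$H^2(\C P^\infty,\Z)$ by a continuous map. By cellular approximation, this map may
be deformed into the three-skeleton of $\C P^\infty$, which is $\mathbb{S}^2$. After
smoothing, we obtain $f_0:M\to\mathbb{S}^2$ that satisfies the assumption of
Theorem \ref{th_flex} for the given form. This proves (iv).
\end{proof}

\end{document}
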